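\documentclass[pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\title{Number--conserving Jastrow model of the dilute Bose gas to third order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jastrow wavefunction of a dilute Bose gas is evaluated in the thermodynamic limit with a rigorous relative error of order $\rho a^3$. No cluster expansion is used. The potential is repulsive, radial and of finite range, and may have a hard core. We minimize the energy over the monotone pair correlations which heal to unity under an attractive auxiliary potential of arbitrary shape. Matching upper and lower bounds give the minimum per particle
$4\pi\rho a\,[1+\frac{128}{15\sqrt\pi}(\rho a^3)^{1/2}+6\pi\rho a^3\ln(\rho a^3)+O(\rho a^3)]$.
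It follows that (i) a single pair function reproduces the Lee--Huang--Yang constant, (ii) the best available upper bound for hard spheres is improved, and (iii) no correlation of this class reaches Wu's logarithmic coefficient $8(4\pi/3-\sqrt3)$. For an explicit correlation attaining the minimum to this accuracy, we also obtain the two--body distribution function and the condensate fraction.
\end{abstract}

\maketitle

\section{Introduction}

The low--density equation of state is a standard test for theories of interacting bosons. In units where the kinetic energy is $-\Delta$, let
\begin{equation}
E_c(\rho)=4\pi\rho a\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+c\,\rho a^3\ln(\rho a^3)\Big],
\label{Ec}
\end{equation}
where $a$ is the scattering length. The second term was found by Lee, Huang and Yang (LHY) \cite{LHY}, following Bogoliubov \cite{Bog}. The ground state energy per particle $e(\rho)$ is predicted \cite{Wu} to be $E_{c_W}+O(\rho^2a^4)$, with $c_W=8(4\pi/3-\sqrt3)\simeq19.65$. The first term was proved in Ref.~\cite{DLY}, and the lower bound including the second in Ref.~\cite{FS}.

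Fantoni, Nguyen, Sarsa and Shenoy \cite{FNSS} obtained a closed--form upper bound from a number--conserving wavefunction with independent pair correlations (IPC). That state cannot accommodate a hard core. Moreover it is the fixed--$N$ counterpart of the quasi--free pairing states \cite{GA}, which miss the LHY constant \cite{ESY}. Cubic operators added to a pairing state recover this constant \cite{YY}. For square integrable potentials they also give the upper bound with $c_W$ \cite{BOSS}.

The Jastrow product \cite{BDJ}
\begin{equation}
\Psi_J(x_1,\dots,x_N)=\prod_{i<j}f(x_i-x_j)
\label{jas}
\end{equation}
also conserves the particle number and contains a single pair function, and it does allow hard cores. Its drawback, stressed in Ref.~\cite{FNSS}, is that hypernetted chain (HNC) calculations \cite{MPF} omit diagrams and so lose the upper bound property. The convergent cluster expansion of Ref.~\cite{BCGOPS} needs correlations shorter than the healing length, and it gives the order of the LHY term but not its constant.

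Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS} noted the difficulty of going further with Eq.~(\ref{jas}). They combined a short--range Jastrow factor with a Bogoliubov transformation in Fock space, and proved $e\le E_0+C\rho a(\rho a^3)^{1/2+\delta}$ for a small $\delta>0$. This is the best bound available for hard cores.

In this paper we treat Eq.~(\ref{jas}) itself, with correlations extending far beyond the healing length. We take $H=-\sum_i\Delta_i+\sum_{i<j}v(x_i-x_j)$ in a periodic box. The potential is radial, takes values in $[0,\infty]$, vanishes for $r>R$, and has $a>0$. The correlation ranges over the monotone functions with integrable $1-f^2$ which obey
\begin{equation}
(-2\Delta+v)f\ge0 .
\label{heal}
\end{equation}
We call them \textit{healing correlations}; the precise definition is in Section II. Such an $f$ solves the scattering equation for $v$ minus an arbitrary nonnegative function, which may depend on $\rho$ in any way. Examples are the scattering solution cut off at any distance, the lowest order constrained variational functions \cite{LOCV} of hard and soft spheres, and functions with Yukawa or screened phonon \cite{RC} tails.

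Let $e[f]$ denote any limit point of the energy per particle of Eq.~(\ref{jas}), as $N\to\infty$ at fixed $\rho$ and $f$. We construct a healing correlation $f_*$ and prove, for small $\rho a^3$, that
\begin{align}
e[f_*]&\le E_{6\pi}(\rho)+C\rho^2a^4,\label{upper}\\
e[f]&\ge E_{6\pi}(\rho)-C\rho^2a^4\quad\text{for every healing correlation } f.
\label{lower}
\end{align}
The constant $C$ and the smallness condition depend only on $R/a$. Since $6\pi\simeq18.85<c_W$, these states are exact at second order and miss Wu's term at third order.

The method is to write the difference between the exact cavity function and a chain formula as a \textit{covariance}, up to a small error. The sign of this covariance gives Eq.~(\ref{lower}), and its smallness gives Eq.~(\ref{upper}).

We use several known tools: the Jackson--Feenberg form of the energy \cite{JF}, the Georgii--Nguyen--Zessin (GNZ) identity \cite{GNZ}, the covariance formula for point process residuals \cite{BMP}, and Herbst's argument for exponential moments \cite{Led}. An operator form of the GNZ identity underlies Ref.~\cite{BBCOS}. Related positivity arguments bound number fluctuations from below \cite{Gin}, and a different maximum principle was used for the Coulomb gas in Ref.~\cite{Thoma}.

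Section II derives the chain formula. In Section III we bound its error for $f_*$ and compute the condensate fraction. Section IV reduces the energy to a quadratic functional and solves the Euler equation. Section V discusses the results and Section VI concludes. Two appendices treat the thermodynamic limit and the kernel estimates.

\section{Chain theory for the Jastrow model}

Throughout we set
\begin{equation}
\ep=\sqrt{\rho a^3},\qquad\kappa=\sqrt\ep,\qquad(1-\kappa)m^2=16\pi\rho a .
\end{equation}
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $R/a$, and $\ep$ is small. Thus $am\asymp Rm\asymp\ep$ and $m^3\asymp\rho\ep$. We write $\hat u(k)=\int e^{-ik\cdot x}u\,dx$, $\int_k=\int d^3k/(2\pi)^3$ and $u^\pm=\max(\pm u,0)$.

\subsection{Healing correlations}

Let $w=1-f^2$ and $\tau_f=vf^2+2|\nabla f|^2$. The scattering solution $f_0$ minimizes $\int\tau_f$ among functions with $1-f\in\dot H^1$, and the minimum is $8\pi a$. It is radial, nonnegative and nondecreasing, and equals $1-a/r$ for $r\ge R$ \cite{LSSY}. Writing $\tau_0=\tau_{f_0}$, its variational equation gives $\Delta f_0^2=\tau_0$ and
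\begin{equation}
8\pi a_f\equiv\int\tau_f=8\pi a+D,\qquad D=\int(2|\nabla d|^2+vd^2),\qquad d=f-f_0 .
\label{D}
\end{equation}

A healing correlation is a continuous, radial, nondecreasing function $f$ with values in $[0,1]$, positive for $r>R$, such that $w$ and $\tau_f$ are integrable and
\begin{equation}
\nu_f\equiv\tau_f-\Delta f^2\ge0
\end{equation}
as a distribution. Formally $\nu_f=f(-2\Delta+v)f$, so this is Eq.~(\ref{heal}) in a form valid for hard cores.

For $r>R$ the condition says that $\zeta(r)=r(1-f)$ is convex. Since $w$ is integrable, $\zeta$ decreases to zero. Hence $\zeta\le R$, and $r^2f'=\zeta-r\zeta'\le3\zeta(r/2)$ for $r\ge2R$. It follows that
\begin{equation}
1-f\le R/r\quad(r>0),\qquad\tau_f\le18R^2/r^4\quad(r\ge2R).
\label{tails}
\end{equation}
The flux of $\nabla f^2$ vanishes at infinity, so $\nu_f$ has mass $8\pi a_f$. The Jackson--Feenberg potential $W=(\tau_f+\nu_f)/2$ is therefore a positive radial measure of mass $8\pi a_f$, and
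\begin{equation}
k^2\hat w=\hat\tau_f-\hat\nu_f,\qquad\hat W=\hat\tau_f-\tfrac12k^2\hat w .
\label{What}
\end{equation}
In a box of side $L$ we use $f_L=\min\{1,f/f(L/3)\}$ in Eq.~(\ref{jas}).

\subsection{The insertion identity}

Appendix A shows that every sequence $N\to\infty$ has a subsequence along which the distribution $|\Psi_J|^2$ converges to a translation invariant random configuration $X=\{x_j\}$ in $\mathbb R^3$. The limit carries a bounded, possibly random, activity $z\ge\rho$, which is held fixed when $X$ is translated or a point is added. The \textit{insertion field}
\begin{equation}
q_x=\frac z\rho\prod_jf^2(x-x_j)
\end{equation}
has mean one, also conditionally on $z$. It satisfies the GNZ identity
\begin{equation}
\Big\langle\sum_jF(x_j,X\setminus x_j)\Big\rangle=\rho\int\av{q_xF(x,X)}\,dx ,
\label{gnz}
\end{equation}
where $F$ may depend on $z$. Given $z$, the $n$--point densities are thus at most $z^n$, which makes all the averages below finite.

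Let $y(x)=\av{q_0q_x}$ be the cavity function. Along the subsequence, the two--body distribution function and the energy converge to
\begin{equation}
g=f^2y,\qquad e[f]=\frac\rho2\int y\,dW ,
\label{JF}
\end{equation}
and
\begin{equation}
\av{(\sqrt{q_x}-\sqrt{q_0})^2}\le|x|^2e[f].
\label{kin}
\end{equation}

\subsection{Screening kernel and trial correlation}

We regularize the Bogoliubov structure function at small $k$ and define two kernels $p$ and $U$ by
\begin{equation}
s=\frac{k}{\sqrt{k^2+m^2}},\qquad S=\kappa+(1-\kappa)s,\qquad\hat p=1-S,\qquad\rho\hat U=\frac1S-1 .
\end{equation}
Then $\int p=1-\kappa$ and $\rho(U-p*U)=p$. Appendix B shows that
\begin{equation}
p(r)\asymp\frac{m^2}{r(1+mr)^3},\qquad0\le U(r)\lesssim\frac{a}{r(1+mr)} .
\label{pU}
\end{equation}
In particular $p$ is positive. By Eq.~(\ref{tails}), $p*w\lesssim\ep$ everywhere for every healing correlation.

The trial correlation is
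\begin{equation}
f_*=c_*f_0\quad(r\le2R),\qquad f_*=1-U/2\quad(r\ge2R),
\label{trial}
\end{equation}
with $c_*$ fixed by continuity. Appendix B shows that it is a healing correlation. It also shows that, for this choice, $w$ and the kernel $h=\rho(w-p*w)$ obey
\begin{gather}
\rho\int w^2+\rho\|w-U\|_1+\|h-p\|_1\lesssim\ep,\qquad
\rho\int w^4+\rho\|w-U\|_2^2+\rho^{-1}\|h-p\|_2^2\lesssim\ep^2,\label{norms}\\
0\le h\le\rho w,\qquad\rho\,p*w^2\lesssim\ep h .\label{point}
\end{gather}

\subsection{Covariance form of the chain equation}

For an arbitrary healing correlation we define the chain function
\begin{equation}
K=(2p-p*p)*w-p*p/\rho,\qquad\rho\hat K=(1-S^2)\rho\hat w-(1-S)^2 .
\label{K}
\end{equation}
If $S$ were equal to $1/(1+\rho\hat w)$, then $\hat K$ would be the usual sum of chain diagrams, $\rho\hat w^2/(1+\rho\hat w)$.

To compare $K$ with $y-1$ we allow a truncation at a level $\Lambda$, equal to $\infty$ in Section III and to $32$ in Section IV. Let
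\begin{equation}
q'_x=\min(q_x,\Lambda),\quad\theta_x=\min(1,\Lambda/q_x),\quad\delta=1-\av{q'_0},\quad G(x)=\Cov(q'_0,q'_x),\quad V=G(0).
\end{equation}
For $t\in L^1\cap L^2$ we introduce the residual
\begin{equation}
M(t)=\sum_jt(x_j)\,\theta_{x_j}(X\setminus x_j)-\rho\int t(x)q'_x\,dx .
\end{equation}
Let $\partial_uF=F(X\cup u)-F(X)$. Equation (\ref{gnz}) gives
\begin{equation}
\av{F\,M(t)}=\rho\int t(u)\av{q'_u\,\partial_uF}\,du ,
\label{ibp}
\end{equation}
so $M(t)$ has mean zero. We apply Eq.~(\ref{ibp}) to $F=q'_x$ and to $F=M(\tilde t)$, using Eq.~(\ref{gnz}) once more for the sum over particles in $\partial_uM(\tilde t)$. The result is
\begin{align}
\av{q'_xM(t)}&=-\rho\int t(u)\,b(x-u)\,du,\label{cov1}\\
\av{M(\tilde t)M(t)}&=\rho\av{\theta_0q'_0}\int\tilde t\,t+\rho^2\iint\tilde t(x)t(u)\,(b+b')(x-u)\,dx\,du,\label{cov2}
\end{align}
where $b(x-u)=-\av{q'_u\partial_uq'_x}$ and $b'(x-u)=\av{q_x\,q'_u(X\cup x)\,\partial_u\theta_x}$.

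Adding a point at $u$ multiplies $q_x$ by $f^2=f^2(x-u)$. Hence $-\partial_uq'_x$ equals $wq'_x$ if $q_x\le\Lambda$, and lies in $[0,w\Lambda]$ otherwise. Furthermore
\[
q'_u(X\cup x)\le f^2q_u,\qquad0\le f^2q_x\partial_u\theta_x\le\Lambda w\,1_{\{q_x>\Lambda\}} .
\]
For $\Lambda=32$, Chebyshev's inequality bounds the probability of $q_x>\Lambda$ by $V$, and so $\av{q_u1_{\{q_x>\Lambda\}}}\le\delta+\Lambda V$. For $\Lambda=\infty$ we have $b=wy$ and $b'=0$. In both cases $|b-w|+|b'|\lesssim(\delta+V)w$.

Now let $Z_x=q'_x+M(p(x-\cdot))/\rho$. Computing its covariance from Eqs.~(\ref{cov1}) and (\ref{cov2}), and using $p*w\lesssim\ep$, we get
\begin{equation}
G(x)=K(x)+\Cov(Z_0,Z_x)+\big(1-\av{\theta_0q'_0}\big)\frac{(p*p)(x)}\rho+O\big(\ep(\delta+V)\big)
\label{chain}
\end{equation}
uniformly in $x$. The second and third terms on the right are continuous and positive definite. This equation takes the place of the diagrammatic summation.

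\section{Fluctuations and density matrices}

In this section $f=f_*$ and $\Lambda=\infty$. Our aim is the bound $\Var Z_0\lesssim\ep^2$. We condition on $z$, and all estimates will be uniform in it. Let
\begin{equation}
\phi_x=\sum_jw(x-x_j)-\ln\frac z\rho,\qquad\bar\phi=\av{\phi_x},\qquad Y_x=\phi_x-\bar\phi\ge-\rho\int w\ge-\frac1\kappa .
\end{equation}
Since $1-w^2\le(1-w)e^w\le1$, we can write
\begin{equation}
q_x=P_xe^{-\phi_x},\qquad0\le P_x\le1,\qquad1-P_x\le Q_x\equiv\sum_jw^2(x-x_j).
\end{equation}
The definition of $h$ gives $Y_0-\int p(x)Y_x\,dx=\rho^{-1}\sum_jh(x_j)-\int h$. By Eq.~(\ref{gnz}),
\begin{equation}
\Big\langle F(\phi_0)\Big(Y_0-\int pY_x\,dx\Big)\Big\rangle=\int h(x)\av{q_xF(\phi_0+w(x))-F(\phi_0)}\,dx .
\label{stein}
\end{equation}
The variables $\phi_0$ and $\phi_x$ have the same law. Therefore, for nondecreasing $F_1$ and $F_2$,
\begin{equation}
\av{F_1(\phi_0)F_2(\phi_x)}\le\av{F_1(\phi_0)F_2(\phi_0)} .
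\label{max}
\end{equation}
This is immediate for step functions and follows in general by superposition. Together with $p\ge0$, it serves as a maximum principle.

\subsection{Negative fluctuations}

For $t\ge0$ let $\av\cdot_t$ be the normalized average with the extra weight $e^{-t\phi_0}$. By Eq.~(\ref{gnz}) the density in this ensemble is $\rho n_t(x)$, where $n_t=e^{-tw}\av{q_x}_t$. Equation (\ref{stein}) becomes
\begin{equation}
\av{Y_0}_t-\int p\av{Y_x}_t=\int h\,(n_t-1).
\label{tilt}
\end{equation}
Equation (\ref{max}) gives $\av{Y_x}_t\ge\av{Y_0}_t$, so the left side is at most $\kappa\av{Y_0}_t\le0$. Thus $\int hn_t\le\int h\le1$, and Eq.~(\ref{point}) yields
\begin{equation}
\int p\av{Q_x}_t=\int(\rho\,p*w^2)\,n_t\lesssim\ep\qquad\text{for all }t\ge0 .
\label{Qt}
\end{equation}

Next we use $Pe^{-u}\ge1-u-(1-P)(1+u^-)$ with $u=\phi_x+tw(x)$. This gives
\[
n_t(x)-1\ge-\av{Y_x}_t-\bar\phi-tw(x)-(1+\kappa^{-1}+|\bar\phi|)\av{Q_x}_t .
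\]
Let $\tilde h=\min(h,p)$. Since $n_t\ge0$, the right side of Eq.~(\ref{tilt}) is at least $\int\tilde h(n_t-1)-C\ep$. After inserting the last inequality, the terms in $Y_x$ combine into $\int(p-\tilde h)\av{Y_x}_t\ge-C\ep/\kappa$. With Eq.~(\ref{Qt}) we obtain
\begin{equation}
\av{\phi_0}_t\ge\Big(1-\int\tilde h\Big)\bar\phi-C\ep|\bar\phi|-C\ep t-C\sqrt\ep,\qquad\kappa\le1-\int\tilde h\le\kappa+C\ep .
\end{equation}
If $\bar\phi\ge0$, the first two terms have a nonnegative sum. If $\bar\phi<0$, the case $t=0$ shows that $|\bar\phi|\lesssim\sqrt\ep$. In either case $\av{\phi_0}_t\ge-C(\sqrt\ep+\ep t)$. Since $-\av{\phi_0}_t$ is the derivative of $\ln\av{e^{-t\phi_0}}$,
\begin{equation}
\av{e^{-t\phi_0}}\le e^{C(\sqrt\ep\,t+\ep t^2)}\qquad(t\ge0).
\label{herbst}
\end{equation}
Consequently every fixed moment of $q_0$ is $O(1)$. For fixed $n$ and $\alpha>0$ we also have $\av{(\phi_0^-)^ne^{4\phi_0^-}}\lesssim\ep^{n/2}$, and the probability of $\phi_0<-\alpha$ is at most $e^{-c_\alpha/\ep}$.

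We also need an upper bound on $\bar\phi$. Jensen's inequality gives $0\le\av{q_0\ln q_0}\le-\bar\phi-\av{q_0Y_0}$. By Eq.~(\ref{gnz}),
\[
\av{q_0Y_0}=\rho\int w(f^2y-1)=-\rho\int w^2+\rho\int(w-w^2)(y-1).
\]
The function $y-1$ is positive definite and $O(1)$, and $\hat U\ge0$. Replacing $w-w^2$ by $U$, at a cost $O(\ep)$, shows that $\av{q_0Y_0}\ge-C\ep$. Hence
\begin{equation}
-C\sqrt\ep\le\bar\phi\le C\ep,\qquad z/\rho=e^{\rho\int w-\bar\phi}\le e^{C/\sqrt\ep}.
\label{mean}
\end{equation}

\subsection{Positive fluctuations}

Let $u=\phi_0^+$ and $T=\av{u^3\min(1,u)}$. We show that $T\lesssim\ep^2$. Put $\Theta(t)=e^{-t}-1+t$, so that
\[
q_x-1\le-\phi_x+\Theta(\phi_x^+)+\Theta(-\phi_x^-).
\]
Taking $F(t)=(t^+)^3$ in Eq.~(\ref{stein}) gives
\begin{gather}
\av{u^4}\le\kappa\bar\phi\av{u^3}+\int(p-h)\av{u^3\phi_x}+\int h\av{u^3\Theta(\phi_x^+)}+J,\\
J=\int h\big\langle u^3\Theta(-\phi_x^-)+6q_x(u^2w+w^3)\big\rangle .\nonumber
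\end{gather}
By H\"older's inequality the second term on the right is at most $C\ep(\av{u^4}+\ep^2)$. By Eq.~(\ref{max}) the third is at most $(\int h)\av{u^4-u^3(1-e^{-u})}$. Since $1/2\le\int h\le1-\kappa+C\ep$ and $\kappa\gg\ep$, the left side absorbs all the terms in $\av{u^4}$. Using Eq.~(\ref{mean}) we are left with
\begin{equation}
T\lesssim\ep^3+\ep\av{u^3}+J .
\label{T}
\end{equation}

Fix a small constant $\alpha$. The event $\phi_x<-\alpha$ contributes at most $e^{C/\sqrt\ep-c/\ep}$ to $J$. This follows from the Schwarz inequality, because $e^{-\phi_x}\le z/\rho$ and $\av{u^6}\lesssim(1+z\int w)^6$.

On the complementary event, $q_x\le3$ and $\Theta(-\phi_x^-)\le(\phi_x^-)^2\le\alpha$. Moreover $\int hw\lesssim\ep$ and $\int hw^3\lesssim\ep^2$. For $0\le t\le\alpha$ one has
\[
tu^3\le\alpha u^3\min(1,u)+t^4/\alpha^3,\qquad tu^2\le\alpha u^3\min(1,u)+t^2/\alpha .
\]
We use the first inequality with $t=(\phi_x^-)^2$ and $t=\ep$, and the second with $t=\ep$. Equation (\ref{T}) becomes $T\le C\alpha T+C_\alpha\ep^2$, and a small enough $\alpha$ gives $T\lesssim\ep^2$.

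\subsection{Pair distribution function and condensate fraction}

Adding points increases $\phi_0$. Equations (\ref{gnz}), (\ref{norms}) and (\ref{herbst}) therefore give, for $n=2,4$,
\[
\av{e^{-n\phi_0}Q_0^2}\lesssim\rho\int w^4+\Big(\rho\int w^2\Big)^2\lesssim\ep^2 .
\]
Consider the nonlinear part of the insertion field,
\[
\mathcal R_x=q_x-1+\phi_x=\Theta(\phi_x)-e^{-\phi_x}(1-P_x).
\]
For $t\ge0$, both $\Theta(t)^2$ and $(1-e^{-t})^4$ are at most $t^3\min(1,t)$. The two preceding subsections then imply
\begin{equation}
\av{\mathcal R_0^2}\lesssim\ep^2,\qquad\av{(q_0-1)^4}\lesssim\ep^2,\qquad V\lesssim\ep .
\label{mom}
\end{equation}
Substituting $q_x=1-\phi_x+\mathcal R_x$ in the definition of $Z$, we find
\[
Z_0=\mathcal R_0-\int p\,\mathcal R_x\,dx+\rho^{-1}\sum_j(p-h)(x_j)+\text{const}.
\]
The third term has second moment at most $\rho^{-1}\|p-h\|_2^2+\|p-h\|_1^2\sup y\lesssim\ep^2$. Hence $\Var Z_0\lesssim\ep^2$. Here $\delta=0$ and $\theta=1$, so Eq.~(\ref{chain}) gives
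\begin{equation}
y=1+K+O(\rho a^3),\qquad g=f_*^2\,[1+K+O(\rho a^3)],
\label{gres}
\end{equation}
uniformly in $x$. These estimates survive the average over $z$.

In the finite box, let $\sigma=\sqrt{q^L}-1$, where $q^L$ is the insertion field of Appendix A, and let a bar denote the spatial average. Since $\overline{q^L}=1$, the condensate fraction is
\[
n_0=\av{(1+\bar\sigma)^2}=\av{(1-\tfrac12\overline{\sigma^2})^2}=1-\av{\sigma_0^2}+O(\av{\sigma_0^4}).
\]
By Eqs.~(\ref{mom}) and (\ref{gres}), every limit point of $n_0$ equals $1-K(0)/4+O(\ep^{3/2})$. Replacing $w$ by $U$ changes $K(0)$ by at most $3\|p\|_2\|w-U\|_2\lesssim\ep^{3/2}$ and turns $\rho\hat K$ into $(1-S)^2/S$. Finally $0\le1/s-1/S\le\kappa/s^2$ and $\int_k(1-s)^2/s=m^3/6\pi^2$. Therefore
\begin{equation}
n_0=1-\frac8{3\sqrt\pi}\sqrt{\rho a^3}+O\big((\rho a^3)^{3/4}\big).
\label{n0}
\end{equation}

\section{Variational energy and Euler equation}

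The chain approximation to Eq.~(\ref{JF}) is
\begin{equation}
\mathcal E[f]=4\pi\rho a_f+\frac\rho2\int K\,dW .
\end{equation}
Appendix B shows that $D\lesssim a\ep$ for $f_*$. Hence Eq.~(\ref{gres}) gives
\begin{equation}
e[f_*]=\mathcal E[f_*]+O(\rho a\ep^2).
\label{estar}
\end{equation}

\subsection{The chain energy as a lower bound}

Let $f$ be any healing correlation, and take $\Lambda=32$. We may assume that $e[f]\le4\pi\rho a(1+5\ep)$. Otherwise Eq.~(\ref{lower}) already holds, because $128/(15\sqrt\pi)<5$.

If $q_0>32$ and $q_x<8$, then $q_0\le4(\sqrt{q_0}-\sqrt{q_x})^2$. So for every configuration
\[
(q_0-q'_0)\,q'_x\ge8(q_0-q'_0)-32(\sqrt{q_0}-\sqrt{q_x})^2 .
\]
With the symmetric term and Eq.~(\ref{kin}), this gives
\[
y(x)\ge(1-\delta)^2+G(x)+\big(16\delta-64|x|^2e[f]\big)^+ .
\]
By Eq.~(\ref{tails}), the ball of radius $18R^2/a$ contains at least half of the mass of $\tau_f$. Its $W$--measure is thus at least $2\pi a_f$. Integration against $W\ge0$ yields
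\begin{equation}
e[f]\ge4\pi\rho a_f(1+2\delta-C\ep^2)+\frac\rho2\int G\,dW .
\label{low1}
\end{equation}

Equation (\ref{tails}) also gives $\hat\tau_f\ge8\pi a_f(1-CRk)$. The measure $\nu_f$ is positive and radial, and $(\sin t)/t\ge-1/\pi$, so $\hat\nu_f\ge-8a_f$. Therefore $\hat W\ge2\pi a_f$ for $k\le c/R$, while $|\hat W|\le8\pi a_f$ everywhere. For a large constant $C_1$, define the finite signed measure $A$ by
\[
\hat A=\hat W+C_1a_f(1-e^{-R^2k^2})\ge2\pi a_f .
\]
Since $|q'_0-q'_x|\le2\sqrt\Lambda\,|\sqrt{q_0}-\sqrt{q_x}|$, Eq.~(\ref{kin}) implies $0\le G(0)-G(x)\lesssim\rho a|x|^2$. Thus
\[
\int G\,dW=\int G\,dA+O(a_f\ep^2).
\]
The function $G$ is positive definite, so $\int G\,dA\ge2\pi a_fV$. Inserting this in Eq.~(\ref{low1}), and recalling that $a_f\ge a$, we obtain
\begin{equation}
D\lesssim a\ep,\qquad\delta+V\lesssim\ep .
\label{apriori}
\end{equation}

The error term in Eq.~(\ref{chain}) is now $O(\ep^2)$. The two positive definite terms there have nonnegative integrals against $A$. Hence $\int G\,dA\ge\int K\,dA-Ca\ep^2$. From Eqs.~(\ref{What}) and (\ref{K}),
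\begin{equation}
\rho|\hat K|\lesssim\frac{m^4}{k^2(k^2+m^2)} ,
\label{Kb}
\end{equation}
so that $|\int K\,d(A-W)|\lesssim am^4R/\rho\lesssim a\ep^2$. Equation (\ref{low1}) finally gives
\begin{equation}
e[f]\ge\mathcal E[f]-C\rho a\ep^2 .
\label{low2}
\end{equation}

\subsection{Reduction to a quadratic functional}

Consider any healing correlation with $D\lesssim a\ep$, and set
\[
\beta(k)=\rho\hat\tau_0(k),\qquad\beta_0=8\pi\rho a,\qquad\gamma=\beta-\beta_0,\qquad\eta=2\rho\hat d .
\]
We have $\tau_0=2a^2/r^4$ for $r>R$, and $\int(1-\cos k\cdot x)\,r^{-4}dx=\pi^2k$. It follows that
\begin{equation}
\gamma=-2\pi^2\rho a^2k+O(m^2R^2k^2),\qquad|\gamma|\lesssim m^2\min(1,Rk).
\label{gamma}
\end{equation}

Write $w=(1-f_0^2)-2d+u$, with $u=d\,(2-f-f_0)$. Equations (\ref{What}) and (\ref{K}) become
\begin{align*}
\rho\hat W&=\tfrac12(\beta+k^2\eta)+\rho(\hat\tau_f-\hat\tau_0)-\tfrac12k^2\rho\hat u,\\
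\rho\hat K&=K_\eta+(1-S^2)\rho\hat u,\qquad K_\eta\equiv(1-S^2)(\beta/k^2-\eta)-(1-S)^2 .
\end{align*}
Equation (\ref{tails}) and Hardy's inequality give $\|u\|_2\lesssim R\sqrt D$.

The difference $\tau_f-\tau_0$ is the integrand of $D$ plus the cross term $2(2\nabla f_0\cdot\nabla d+vf_0d)$. The cross term has integral zero, so its Fourier transform can be computed with the kernel $\cos k\cdot x-1$. The Schwarz inequality and Eq.~(\ref{gamma}) then give
\[
|\hat\tau_f-\hat\tau_0|\lesssim D+\sqrt{D|\gamma|/\rho}\lesssim a\ep\big(1+\sqrt{k/m}\big).
\]

Now
\[
\rho^2\hat W\hat K-\tfrac12(\beta+k^2\eta)K_\eta=\rho^2(\hat\tau_f-\hat\tau_0)\hat K+\tfrac12\rho\hat u\,\big[(1-S^2)(\beta+k^2\eta)-k^2\rho\hat K\big].
\]
By Eq.~(\ref{Kb}) the first term on the right has integral $O(\rho a\ep m^3)$. The square bracket has $L^2$ norm $O(m^{7/2})$, because $1-S^2\lesssim m^2/(k^2+m^2)$ and $\|k\eta\|_2\lesssim\rho\sqrt D\lesssim m^{5/2}$. The second term therefore also has integral $O(\rho a\ep m^3)=O(\rho^2a\ep^2)$. Using Eq.~(\ref{D}) we arrive at
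\begin{equation}
\mathcal E[f]=4\pi\rho a+\frac\rho2\int vd^2+\frac1{2\rho}\int_k\Phi(\eta,\beta)+O(\rho a\ep^2),
\label{red}
\end{equation}
where $\Phi(\eta,\beta)=\frac12k^2\eta^2+\frac12(\beta+k^2\eta)K_\eta$.

\subsection{The Euler equation}

The functional in Eq.~(\ref{red}) is diagonal in $k$. Its Euler equation is $2S^2\eta=(1-S)^2$, and completing the square gives
\begin{gather}
\Phi(\eta,\beta)=\tfrac12k^2S^2(\eta-\eta_*)^2+\Phi_0(\beta),\qquad\eta_*=\frac{(1-S)^2}{2S^2},\label{square}\\
\Phi_0(\beta)=\frac{(1-S^2)\beta^2}{2k^2}-\frac{(1-S)^2\beta}2-\frac{k^2(1-S)^4}{8S^2} .\nonumber
\end{gather}
No constraint on $\eta$ has been imposed in this minimization.

We check that $f_*$ solves the Euler equation accurately enough. Let $d_1=a/r-U/2$, so that $\eta_1\equiv2\rho\hat d_1=\beta_0/k^2+1-1/S$. Appendix B shows that, for $f=f_*$,
\begin{equation}
\int vd^2+\|\nabla(d-d_1)\|_2^2\lesssim a\ep^2 .
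\label{dd}
\end{equation}
Let $S_B=(1+2\beta_0/k^2)^{-1/2}$ be the Bogoliubov structure function. Then $\eta_1-\eta_*=\frac12(S_B^{-2}-S^{-2})$. From $S_B^{-2}=\kappa+(1-\kappa)/s^2$ one finds
\[
\frac{S^2}{S_B^2}-1=\kappa(1-\kappa)\frac{(1-s)^2(S+s+sS)}{s^2}\ge0 .
\]
Therefore
\begin{equation}
\mathcal L\equiv\tfrac12k^2S^2(\eta_1-\eta_*)^2=\frac{k^2}{8S^2}\Big(\frac{S^2}{S_B^2}-1\Big)^2\le\frac98\kappa^2k^2\frac{(1-s)^4}{s^4},\qquad\int_k\mathcal L\lesssim\kappa^2m^5\lesssim\rho^2a\ep^2 .
\label{loss}
\end{equation}

Define
\begin{equation}
e_*=4\pi\rho a+\frac1{2\rho}\int_k\Phi_0(\beta).
\end{equation}
Equations (\ref{estar}) and (\ref{red})--(\ref{loss}) give $e[f_*]=e_*+O(\rho a\ep^2)$. For the correlations of Section IV A, Eqs.~(\ref{apriori}), (\ref{low2}), (\ref{red}) and (\ref{square}) give $e[f]\ge e_*-C\rho a\ep^2$. It remains to evaluate $e_*$.

\subsection{Bogoliubov term and logarithmic term}

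We first replace $\beta$ by $\beta_0$. Direct substitution gives
\[
\Phi_0(\beta_0)+\mathcal L=\Phi(\eta_1,\beta_0)=\mathcal B(S),\qquad\mathcal B(S)\equiv\frac{\beta_0^2}{2k^2}-\beta_0(1-S)+\frac{k^2(1-S)^2}{2S}.
\]
Since $S_B\le S\le1$,
\[
0\le\mathcal B(S)-\mathcal B(S_B)=\frac{k^2}{2S}\Big(\frac S{S_B}-1\Big)^2\le\mathcal L .
\]
Hence $|\Phi_0(\beta_0)-\mathcal B(S_B)|\le\mathcal L$. The remaining integral is the standard one \cite{LHY},
\begin{equation}
\frac1{2\rho}\int_k\mathcal B(S_B)=\frac1{2\rho}\int_k\Big[\sqrt{k^4+2\beta_0k^2}-k^2-\beta_0+\frac{\beta_0^2}{2k^2}\Big]=4\pi\rho a\,\frac{128}{15\sqrt\pi}\,\ep .
\label{lhy}
\end{equation}

The momentum dependence of $\beta$ adds
\[
\Phi_0(\beta)-\Phi_0(\beta_0)=\gamma\,\Gamma+\frac{(1-S^2)\gamma^2}{2k^2},\qquad\Gamma=\frac{(1-S^2)\beta_0}{k^2}-\frac{(1-S)^2}2 .
\]
For $k\le m$ we have $|\Gamma|\lesssim m^2/k^2$. For $k\ge m$ we have $1-S=\beta_0/k^2+O(m^4/k^4)$, and so $\Gamma=3\beta_0^2/2k^4+O(m^6/k^6)$.

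By Eq.~(\ref{gamma}), the term in $\gamma^2$ has integral $O(m^6R)=O(\rho^2a\ep^2)$. The same bound holds for $\gamma\Gamma$ in the regions $k\le m$ and $k\ge1/R$, and for its subleading parts in between. What remains is
\begin{equation}
\frac1{2\rho}\int_m^{1/R}\frac{k^2dk}{2\pi^2}\,(-2\pi^2\rho a^2k)\,\frac{3\beta_0^2}{2k^4}
=-48\pi^2\rho^2a^4\ln\frac1{mR}=24\pi^2\rho^2a^4\ln(\rho a^3)+O(\rho^2a^4).
\label{log}
\end{equation}
Equations (\ref{lhy}) and (\ref{log}) give $e_*=E_{6\pi}+O(\rho^2a^4)$. This completes the proof of Eqs.~(\ref{upper}) and (\ref{lower}).

\section{Results}

Let $e_J(\rho)$ be the infimum of $e[f]$ over all healing correlations. We have shown that
\begin{equation}
e_J(\rho)=4\pi\rho a\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+6\pi\rho a^3\ln(\rho a^3)+O(\rho a^3)\Big].
\label{main}
\end{equation}
We compare this with earlier work.

\begin{description}
\item[(i)] Fournais and Solovej \cite{FS} proved $e\ge E_0-C\rho a(\rho a^3)^{1/2+\delta}$, for some $\delta>0$, for the potentials considered here. The Jastrow state built on Eq.~(\ref{trial}) is therefore exact at second order. It keeps the fixed particle number, the single pair function and the rigorous upper bound of the IPC model \cite{FNSS}. It does not require $a$ to be close to its Born approximation, or $v$ to be integrable.

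\item[(ii)] The variational principle gives $e\le E_{6\pi}+C\rho^2a^4$. For hard spheres, and for the other radial potentials which are not square integrable, this improves the bound of Ref.~\cite{BBCOS}. The positive error term of that work is replaced by a negative term with an explicit coefficient. In particular, the hard--sphere energy lies strictly below the two--term LHY expression at all sufficiently small densities.

\item[(iii)] For radial, compactly supported $v\ge0$ in $L^2$, Theorem 1 of Ref.~\cite{BOSS} states that $e\le E_{c_W}+C_v\rho^2a^4$ at small density. For these potentials that bound is lower than ours. Combined with Eq.~(\ref{lower}), it shows that every healing correlation satisfies
\begin{equation}
e[f]-e(\rho)\ge4\pi\rho^2a^4\Big[\Big(\frac{14\pi}3-8\sqrt3\Big)\,|\ln(\rho a^3)|-C_v\Big].
\label{gap}
\end{equation}
Here $14\pi/3-8\sqrt3\simeq0.804$, about $4\%$ of $c_W$. This applies to the soft spheres studied in Refs.~\cite{FNSS,MPF}. No choice of healing distance or healing potential can remove the difference.

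\item[(iv)] The coefficient $6\pi$ does not depend on the shape of $v$. It originates in the tail $2a^2/r^4$ of the pair kinetic energy, through the term linear in $k$ in Eq.~(\ref{gamma}).

\item[(v)] Equation (\ref{gres}) bounds everything omitted by the chain formula by $C\rho a^3$. This holds although $\rho\int w\asymp(\rho a^3)^{-1/4}$ is large, so that the usual convergence condition for the cluster series fails. The depletion in Eq.~(\ref{n0}) is Bogoliubov's. The same leading value has been announced for the exact hard--sphere ground state \cite{OAI}.
\end{description}

\section{Conclusions and perspectives}

We have determined the optimal energy of Jastrow states with healing correlations through the logarithmic order, for all repulsive radial potentials of finite range. Both bounds come from Eq.~(\ref{chain}), in which the leading correction to the chain formula is positive definite.

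The lower bound uses Eq.~(\ref{heal}) in an essential way. That condition makes the Jackson--Feenberg potential positive, both in real space and at small momenta. We expect the coefficient $6\pi$ to be optimal among all pair functions, since the unconstrained minimum of Eq.~(\ref{square}) is attained within the class to the required accuracy. We have not proved this. For unrestricted $f$ our results give only the upper bound.

Two extensions suggest themselves. The first is to remove the regulator $\kappa$, which cuts off the $1/r^2$ phonon tail of $f_*$. This would allow a study of the long wavelength sum rules discussed in Ref.~\cite{FNSS}. The second is to include a triplet factor in the insertion field, which is the natural way to recover the energy difference in Eq.~(\ref{gap}).

\appendix

\section{Thermodynamic limit}

Here $f$ and $\rho$ are fixed, $\Omega=L^3=N/\rho$, and constants may depend on $f$. For a configuration $X$ of at most $N$ points on the torus let
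\[
I(X)=\frac1\Omega\int\prod_jf_L^2(x-x_j)\,dx,\qquad q^L_x(X)=\frac1{I(X)}\prod_jf_L^2(x-x_j),\qquad z_L=\frac\rho{I(X)} .
\]
The points at distance at least $2R$ from $X$ fill at least half of the box. At such distances $f\ge1/2$, so $f_L^2\ge e^{-2w}$. Jensen's inequality gives
\[
\tfrac12e^{-4\rho\int w}\le I(X)\le1 .
\]
Thus $z_L$ and $q^L$ are bounded uniformly in $L$. Removing a point changes $I$ by at most $\int w/\Omega$.

Let $X$ be distributed according to $|\Psi_J|^2$, and let $X'$ and $X''$ be obtained by deleting $x_1$, or $x_1$ and $x_2$. Given $X'$, the density of $x_1$ is $q^L_x(X')/\Omega$. Hence the $n$--point densities are at most $C^n$, and
\begin{equation}
\Big\langle\sum_jF(x_j,X\setminus x_j)\Big\rangle=\rho\int\av{q^L_x(X')F(x,X')}\,dx .
\label{gnzL}
\end{equation}
The pairs $(X,z_L)$ are tight, so they converge in law along a subsequence to a translation invariant limit $(X,z)$. The same limit results from $X'$ and $X''$, since the deleted points leave every bounded region with probability tending to one.

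If $1-f_L^2$ is replaced in the product $\prod_jf_L^2(x-x_j)$ by a continuous, compactly supported $\tilde w$ with values in $[0,1]$, the mean absolute change is at most $\rho\|1-f_L^2-\tilde w\|_1$. This can be made uniformly small for large $L$. Therefore the bounded variables $q^L_x$ converge in law to $q_x$, jointly with $(X,z_L)$.

We can now pass to the limit in Eq.~(\ref{gnzL}) for bounded, continuous, local $F$, compactly supported in $x$ and depending continuously on the activity. The bound on the two--point density provides uniform integrability. This proves Eq.~(\ref{gnz}), which extends to measurable $F$ as an identity between measures. Translation invariance and $\int q^L_x\,dx=\Omega$ give $\av{q^L_0F(z_L)}=\av{F(z_L)}$. Hence $q_0$ has conditional mean one given $z$.

Given $X''$, the joint density of $x_1$ and $x_2$ is
\[
\Omega^{-2}f_L^2(x_1-x_2)\,q^L_{x_1}(X'')\,q^L_{x_2}(X'')\,[1+O(1/\Omega)].
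\]
The pair density is therefore $\Omega^{-2}f_L^2y_L$, where $y_L\to y$ pointwise and boundedly.

To compute the energy, write $\Psi_J=f_L(x_1-x_2)\,\Xi$. In $|\nabla_1\Psi_J|^2$ we expand one of the two gradients as a sum over the partners of particle $1$. The term with partner $2$ is $|\nabla f_L|^2\Xi^2+\frac14\nabla f_L^2\cdot\nabla_1\Xi^2$. Integrating by parts, summing over ordered pairs and adding the potential energy, we get the energy per particle
\[
\frac{N-1}{2\Omega}\int y_L\,dW_L,\qquad W_L=\tau_{f_L}-\tfrac12\Delta f_L^2 .
\]
The measure $W_L$ equals $W/f^2(L/3)$ in $r<L/3$, plus a surface measure of mass $O(r^2f')$ at $r=L/3$, which tends to zero. Thus $W_L\to W$ in total variation, and Eq.~(\ref{JF}) follows.

Finally, for normalized $\Psi_J$,
\[
\Big\langle\Big(\sqrt{q^L_x(X')}-\sqrt{q^L_0(X')}\Big)^2\Big\rangle=\|\Psi_J(x_1+x,\dots)-\Psi_J\|^2\le|x|^2\|\nabla_1\Psi_J\|^2 .
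\]
Since $v\ge0$, this gives Eq.~(\ref{kin}).

\section{Kernel estimates}

An elementary integration gives
\[
1-s=\frac2\pi\int_0^m\frac{\lambda^2\,d\lambda}{\sqrt{m^2-\lambda^2}\,(k^2+\lambda^2)} .
\]
The inverse transform of $1/(k^2+\lambda^2)$ is $e^{-\lambda r}/4\pi r$. This proves the first part of Eq.~(\ref{pU}).

As a function of $k^2$, $s$ is analytic with positive real part off the cut $[-m^2,0]$. So $1/S-1$ is bounded and analytic there, and behaves as $\beta_0/k^2$ at infinity. Cauchy's formula gives
\[
\rho\hat U=\int_0^m\frac{\omega(\lambda)\,d\lambda}{k^2+\lambda^2},\qquad\omega=\frac{2\lambda}\pi\,\frac t{\kappa^2+t^2},\qquad t=\frac{(1-\kappa)\lambda}{\sqrt{m^2-\lambda^2}} .
\]
Here $0\le\omega\lesssim m$ and $\int\omega=\beta_0$. This proves the second part of Eq.~(\ref{pU}), and also $2ae^{-mr}/r\le U\le2a/r$.

The function $\zeta_*=rU/2$ is $a$ times an average of $e^{-\lambda r}$ over $0\le\lambda\le m$. It is convex and decreasing, with $\zeta_*(0)=a$ and $|\zeta_*'|\le am$. Continuity in Eq.~(\ref{trial}) requires
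\[
c_*-1=\frac{a-\zeta_*(2R)}{2R-a},\qquad\text{so that}\qquad-\zeta_*'(2R)\le c_*-1\le2am .
\]
The lower inequality makes $rf_*$ concave on $r>R$, including the matching point. For $r<2R$ we have $\nu_{f_*}=0$. Since $U$ is positive, decreasing and integrable, $f_*$ is a healing correlation.

The same representation gives $|\nabla d_1|\lesssim am^2$ and $\|\nabla d_1\|_2^2\lesssim a^2m$. We have $d=(c_*-1)f_0$ for $r\le2R$ and $d=d_1$ outside. Equation (\ref{dd}) and the bound $D\lesssim a\ep$ follow.

For $r\ge2R$ we have $w=U-U^2/4$. For $r\le2R$ we have $w\asymp1$ and $U\gtrsim1$. Hence, everywhere,
\[
w\lesssim\min(1,U),\qquad|U-w|\lesssim\min(U,U^2).
\]
Together with $\rho\int U^2\lesssim\ep$ and $h-p=\rho(w-U)-\rho\,p*(w-U)$, this gives Eq.~(\ref{norms}).

It remains to prove Eq.~(\ref{point}). In terms of $t=mr$ we have $p\asymp m^3t^{-1}(1+t)^{-3}$ and $\rho U^2\lesssim\ep m^3t^{-2}(1+t)^{-2}$. The convolution of these two profiles is $O(1+|\ln t|)$ for $t\le1$. It is $O(t^{-4})$ for $t\ge1$, because both are integrable and one of the two arguments is at least $t/2$. Thus $\rho\,p*U^2\lesssim\ep p$. Since also $p*w\lesssim\ep$, we get
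\[
\rho\,p*w^2\lesssim\ep\min(\rho,p).
\]
For $mr\le c_0$, with $c_0$ a small constant, $w\gtrsim\min(1,a/r)$ exceeds $2\,p*w$. There $h\gtrsim\rho\min(1,a/r)\gtrsim\min(\rho,p)$. For $mr\ge c_0$ we have $|h-p|\lesssim\rho U^2+\rho\,p*U^2\lesssim\ep p$. So $h\gtrsim\min(\rho,p)$ everywhere, which proves Eq.~(\ref{point}).

\end{document}
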